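\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hd}{\mathcal{H}^d}
\newcommand{\Size}{\mathbb{S}}
\newcommand{\Mass}{\mathbb{M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\cur}[1]{[\![#1]\!]}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Lipschitz retractions onto minimal sets and minimal cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dimensions in which all minimal sets in the sense of Almgren, of arbitrary codimension in Euclidean space, are local Lipschitz retracts. This is the case exactly in dimensions at most $2$, and for minimal cones exactly in dimensions at most $3$. The counterexamples are supports of size-minimizing integral currents. They also show that a $3$-dimensional minimal set need not be locally homeomorphic to its tangent cone, so that the regularity theorems of Taylor and David do not extend to dimension $3$. Finally, we give smooth embedded boundaries for which the support of the unique size minimizer is not even a continuous neighborhood retract.
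\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and main theorem}

Almgren's minimal sets \cite{Alm76} are the standard model of soap films. They are closed sets whose $d$-dimensional measure cannot be lowered by a local Lipschitz deformation, where the deformation is allowed to merge different sheets. Typical examples are the supports of integral currents that minimize \emph{size}, that is, area counted without multiplicity.

In several versions of Plateau's problem the direct method produces a minimal set $E$ as the limit of a minimizing sequence, and the difficulty is to show that $E$ is itself a competitor. For instance, the masses along a size-minimizing sequence may be unbounded, and it is not clear that $E$ carries an integral current with the prescribed boundary. The natural remedy is a Lipschitz retraction from a neighborhood of $E$ onto $E$, which pushes any nearby competitor into $E$; see \cite{DPH, DP09, Da14} for these problems. For surfaces in $\R^3$, local retractions at interior points are provided by Taylor's theorem \cite{Ta}.

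\begin{definition}
A \emph{local retraction} onto $E\subset\R^n$ at $x\in E$ is a continuous map $r:V\to E$, defined on a neighborhood $V$ of $x$ in $\R^n$, which fixes every point of $E\cap V$. If a Lipschitz one exists at every point of $E$, we call $E$ a \emph{local Lipschitz retract}.
\end{definition}

\begin{question}\label{q:sets}
For which $d$ is every $d$-dimensional minimal set a local Lipschitz retract?
\end{question}

To construct retractions by blow-up, one first needs them on the tangent cones.

\begin{question}\label{q:cones}
For which $d$ is every $d$-dimensional minimal cone a local Lipschitz retract?
\end{question}

The answers are $d\le2$ and $d\le 3$ respectively. Our main theorem gives the counterexamples.

\begin{thm}\label{t:main}
The following hold.
\begin{enumerate}
\item Let $d\geq3$, $n\geq d+3$ and $\beta\in(0,1]$. There is a size-minimizing integral $d$-current in $\R^n$ whose support $E$ is the union of two real analytic discs meeting at a single interior point, and at this point there is no $\beta$-H\"older local retraction onto $E$.
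\item Let $d\geq4$ and $n\geq d+4$. There is a $d$-dimensional real algebraic minimal cone in $\R^n$ which has no Lipschitz local retraction at its vertex.
\end{enumerate}
\end{thm}

Neither bound on $d$ can be lowered, in any codimension.

\begin{thm}\label{t:sharp}
For every $n$, each minimal set of dimension $d\leq2$ in an open subset of $\R^n$, and each minimal cone of dimension $d\leq3$ in $\R^n$, is a local Lipschitz retract.
\end{thm}

\begin{remark}
Mass minimizers behave differently. The complex curve $\{w^2=z^3\}$ has real dimension $2$, minimizes mass, and is not a local Lipschitz retract. It is not a minimal set, since near the origin one gains area by merging its two sheets.
\end{remark}

\begin{remark}
We do not decide whether every smooth closed oriented submanifold of $\R^n$ bounds a size-minimizing integral current. Our results show only that, for $d\geq3$, a proof cannot rely on the minimizer being a retract. Nor do we claim that the codimensions in Theorem \ref{t:main} are optimal; the case of $3$-dimensional minimal sets in $\R^4$ is not settled here.
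\end{remark}

\subsection{Corollaries of the main result}

By Taylor \cite{Ta} in $\R^3$ and David \cite{Da09} in $\R^n$, a $2$-dimensional minimal set is, near each of its points, bi-H\"older equivalent to a tangent cone. The construction behind Theorem \ref{t:main} shows that this stops at dimension $2$, even topologically.

\begin{cor}\label{c:topology}
Let $d\geq3$, and let $X\subset\R^{d+3}$ be the union of two $d$-planes meeting orthogonally along a $(d-2)$-plane.
\begin{enumerate}
\item There is a minimal set whose unique tangent cone at $0$ is $X$, and whose germ at $0$ is not homeomorphic to that of $X$.
\item If $d\geq4$, the germs of minimal sets with tangent cone $X$ have infinitely many topological types.
\item Every germ of a real analytic subset of $\R^{d-2}$ is the singular set of a germ of a $d$-dimensional minimal set in $\R^{d+3}$.
\end{enumerate}
\end{cor}

At the boundary even continuous retractions can fail to exist.

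\begin{thm}\label{t:boundary}
Let $d\geq3$ and let $K\subset\R^{d-2}$ be compact. There are two disjoint, smoothly embedded, oriented $(d-1)$-spheres in $\R^{d+2}$ whose union bounds a unique size-minimizing integral current. Its support consists of two closed $d$-discs intersecting exactly in $K$. If $K$ is infinite and totally disconnected, the support is not a neighborhood retract.
\end{thm}

\subsection{Overview of the proof}

A Lipschitz retraction forces nearby points of $E$ to be joined in $E$ by a path of comparable diameter. We violate this with two sheets that are tangent in some directions. They cannot be tangent in all directions, for then they would merge. We therefore keep two directions of each sheet orthogonal to the whole of the other sheet. A projection inequality then shows that the union is size-minimizing, whatever the sheets do in the remaining $d-2$ directions (Proposition \ref{p:sum}). For $d\geq3$ this leaves room for contact of any order. For cones one more direction is taken up by the rays.

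For Theorem \ref{t:sharp} we do not parametrize $E$ by a tangent cone, and so we need neither uniqueness of the cone nor a rate of convergence. We first retract a thin conical neighborhood onto $E$. Composing this retraction with a strong dilation toward the singular point gives a strict contraction of $E$, and its iterates extend the retraction to a full ball (Proposition \ref{p:retract}).

\medskip
\noindent\textbf{Previous literature.}
The projection argument for surfaces lying in orthogonal subspaces is classical. It goes back to Almgren and Morgan, and Morgan also used coordinate projections to show that certain complex varieties minimize among unoriented surfaces; see \cite{Mo83, Mo84}. Liang \cite{Li} used it for minimal sets. We include the short proofs of the versions for size that we need.

Letting two minimizing sheets cross along a prescribed set is also the idea behind Liu's mass minimizers with fractal singular sets, which live in smooth Riemannian metrics \cite{Liu}. Mass minimizers with smooth boundary and infinite topology were constructed by De Lellis, De Philippis and Hirsch \cite{DDH}. For the existence theory of size minimizers we refer to Morgan \cite{Mo89}, De Pauw and Hardt \cite{DPH}, and De Pauw \cite{DP09}.

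The closest earlier examples are Sz\'ekelyhidi's area-minimizing hypersurfaces with an isolated singularity and a cylindrical tangent cone \cite{Sz}. They have dimension at least $8$ and are not cones. They are not homeomorphic to their tangent cones, and their necks, which shrink faster than linearly, already point to a negative answer to Question \ref{q:sets} in high dimensions. Our contribution is the exact range of dimensions, for sets and for cones. On the positive side, David \cite{Da10} proved $C^{1,\alpha}$ equivalence with the tangent cone for $2$-dimensional minimal sets when the cone has the \emph{full length} property. This gives Lipschitz retractions under that hypothesis, which Theorem \ref{t:sharp} does not require.

Section \ref{s:prelim} fixes the notation and states the regularity results that we quote. Section \ref{s:GMT} contains the minimality statements, and Section \ref{s:proof} the proofs of Theorem \ref{t:main} and Corollary \ref{c:topology}. Theorems \ref{t:sharp} and \ref{t:boundary} are proved in Sections \ref{s:sharp} and \ref{s:boundary}.

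\section{Notation and preliminary results}\label{s:prelim}

\subsection{Minimal sets and size}

Let $U\subset\R^n$ be open, and let $E\subset U$ be relatively closed, of locally finite $\Hd$-measure, and equal to the support of $\Hd|_E$. We call $E$ a \emph{minimal set} in $U$ if
\[
\Hd(E\cap B)\leq\Hd(\varphi(E\cap B))
\]
whenever $B\subset U$ is a closed ball and $\varphi:\R^n\to\R^n$ is a Lipschitz map with $\varphi(B)\subset B$ which is the identity outside $B$. A \emph{minimal cone} is a minimal set in $\R^n$ that is invariant under positive dilations.

For currents we follow \cite{Fe}; integral currents have compact support. The \emph{carrier} of an integral $d$-current $S$ is the rectifiable set on which its multiplicity is nonzero. Its $\Hd$-measure is the \emph{size} $\Size(S)$, so that $\Size(S)\le\Mass(S)$. We say that $T$ is \emph{size-minimizing} if $\Size(T)\leq\Size(S)$ for all integral currents $S$ with $\partial S=\partial T$.

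If $S$ has carrier $F$ and $\varphi$ is Lipschitz, then the carrier of $\varphi_\sharp S$ lies in $\varphi(F)$, up to a null set. This has two consequences.
\begin{itemize}
\item If $T$ is size-minimizing and $\Hd(\spt T)=\Size(T)$, then $\spt T\setminus\spt\partial T$ is a minimal set in $\R^n\setminus\spt\partial T$.
\item A current which is size-minimizing in a linear subspace is size-minimizing in the whole space, by orthogonal projection.
\end{itemize}
For a linear map $p$ and a $d$-plane $\xi$, let $J_p(\xi)$ be the $d$-dimensional Jacobian of $p|_\xi$. For $F$ rectifiable, the area formula gives
\begin{equation}\label{e:area}
\int_FJ_p(T_xF)\,d\Hd(x)=\int\#(F\cap p^{-1}(y))\,d\Hd(y)\geq\Hd(p(F)).
\end{equation}

\subsection{Regularity theory}

The next two results are used only in Section \ref{s:sharp}. A \emph{$Y$-set} is the union of three $d$-dimensional half-planes meeting at angles of $120^\circ$ along their common boundary, called the spine. Minimal sets are rectifiable \cite{Alm76}, and with multiplicity one they are stationary varifolds. Convergence of minimal sets means local Hausdorff convergence together with weak convergence of the measures $\Hd|_E$.

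\begin{thm}[David \cite{Da09}]\label{t:David}
Let $E$ be a minimal set and $x\in E$.
\begin{enumerate}
\item For every sequence $\rho_i\to0$, a subsequence of $(E-x)/\rho_i$ converges to a minimal cone.
\item If $\R\times C$ is a minimal cone, then so is $C$.
\item Near each point $e\neq0$, a minimal cone of dimension at most $2$ containing $e$ coincides with a plane, or with a $Y$-set whose spine contains $e$.
\end{enumerate}
\end{thm}

\begin{thm}[Allard \cite{All}, Simon \cite{Si}; see also \cite{CES}]\label{t:eps}
Let $Z$ be a $d$-plane through $0$, or a $Y$-set whose spine contains $0$. Let $E_i$ be minimal sets in $B(0,2)$ converging to $Z$. Then on compact subsets, for large $i$, the set $E_i$ consists of one $C^1$ sheet, respectively of three $C^1$ sheets with a common boundary, and the sheets converge in $C^1$ to those of $Z$. In particular, for large $i$ there is a $2$-bi-Lipschitz map $\Phi_i:Z\cap\overline B(0,1)\to E_i$ whose image contains $E_i\cap B(0,1/2)$.
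\end{thm}

\begin{cor}\label{c:eps}
There is $\Lambda=\Lambda(n)$ such that, in the situation of Theorem \ref{t:eps} and for large $i$, some $\Lambda$-Lipschitz map $\R^n\to E_i$ fixes $E_i\cap B(0,1/2)$.
\end{cor}

\begin{proof}
The set $Z\cap\overline B(0,1)$ is a Lipschitz retract of $\R^n$, with a uniform constant. Extend $\Phi_i^{-1}$ to $\R^n$ by Kirszbraun's theorem, retract onto $Z\cap\overline B(0,1)$, and apply $\Phi_i$.
\end{proof}

\section{Geometric measure theory propositions}\label{s:GMT}

\subsection{Sums of size minimizers}

Consider an orthogonal decomposition
\begin{equation}\label{e:splitting}
\R^n=L\oplus W_1\oplus W_2,\qquad\dim L=d-2.
\end{equation}
Put $V_i=L\oplus W_i$, and let $p_i$ be the orthogonal projection onto $V_i$.

\begin{lem}\label{l:projection}
Every $d$-plane $\xi\subset\R^n$ satisfies $J_{p_1}(\xi)+J_{p_2}(\xi)\leq1$.
\end{lem}

\begin{proof}
Since $\dim(\xi\cap L^\perp)\geq2$, the plane $\xi$ has an orthonormal basis $e_1,\dots,e_d$ with $e_1,e_2\in W_1\oplus W_2$. By Hadamard's inequality,
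\[
J_{p_i}(\xi)\leq|p_ie_1|\,|p_ie_2|\leq\tfrac12\left(|p_ie_1|^2+|p_ie_2|^2\right).
\]
Now add, and use $|p_1e_j|^2+|p_2e_j|^2=1$ for $j=1,2$.
\end{proof}

\begin{pro}\label{p:sum}
If $T_i$ is a size-minimizing integral $d$-current in $V_i$ for $i=1,2$, then $T_1+T_2$ is size-minimizing in $\R^n$.
\end{pro}

\begin{proof}
Let $S$ be an integral current with carrier $F$ and $\partial S=\partial T_1+\partial T_2$. The rectifiable $d$-currents $(p_1)_\sharp T_2$ and $(p_2)_\sharp T_1$ are carried by $L$, so they vanish. Hence $\partial(p_i)_\sharp S=\partial T_i$, and therefore $\Hd(p_i(F))\geq\Size(T_i)$. By Lemma \ref{l:projection} and \eqref{e:area},
\begin{equation}\label{e:chain}
\Size(S)\geq\int_F(J_{p_1}+J_{p_2})\,d\Hd\geq\Hd(p_1(F))+\Hd(p_2(F))\geq\Size(T_1)+\Size(T_2).
\end{equation}
The last sum equals $\Size(T_1+T_2)$, because $\Hd(V_1\cap V_2)=0$.
\end{proof}

In all our examples $\dim W_1=2$, and $T_1$ is the current of a compact smooth domain in the $d$-plane $V_1$. By the constancy theorem it is the only integral current in $V_1$ with its boundary, so it is size-minimizing. We now give two curved choices for $T_2$.

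\subsection{Minimal graphs and a quadric cone}

\begin{lem}\label{l:graph}
Let $D\subset\R^d$ be a closed ball, $d\ge 2$, and let $u$ be a smooth solution of the minimal surface equation near $D$. Then the current $G$ of the graph of $u|_D$ is size-minimizing in $\R^{d+1}$.
\end{lem}

\begin{proof}
Let $\partial S=\partial G$. The nearest point projection onto $D\times\R$ does not increase size, so we may assume $\spt S\subset D\times\R$. Then $S-G=\partial\cur{h}$, where $\cur h$ is the $(d+1)$-current given by a compactly supported integer-valued $BV$ function $h$ vanishing outside $D\times\R$.

Let $g$ be the indicator function of $\{(x,t):x\in D,\ t<u(x)\}$, and orient $G$ as part of the boundary of this set. Define
\[
h'=\min\{\max\{h+g,0\},1\}-g,\qquad S'=G+\partial\cur{h'}.
\]
In the open cylinder, $S$ is the boundary of $\cur{h+g}$ and $S'$ is the boundary of its truncation to the values $0$ and $1$. On $\partial D\times\R$, the multiplicities of $S$ and $S'$ are the traces of $|h|$ and $|h'|$, and $|h'|\leq\min\{1,|h|\}$. Thus $S'$ has multiplicity one and its carrier lies in that of $S$. This gives $\Mass(S')\leq\Size(S)$.

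The unit normal of the graph, extended by vertical translation, is divergence free near $D\times\R$. It therefore calibrates $G$, and $\Size(G)=\Mass(G)\leq\Mass(S')$.
\end{proof}

For $d\geq4$, consider the $d$-dimensional cone
\[
Q=\{z\in\C^3:z_1z_2+z_2z_3+z_3z_1=0\}\times\R^{d-4}\subset\C^3\times\R^{d-4},
\]
where the first factor has the complex orientation.

\begin{lem}\label{l:quadric}
For every $R>0$, the current of $Q_R=Q\cap\overline B(0,R)$ is size-minimizing.
\end{lem}

\begin{proof}
Let $\pi_j:\C^3\times\R^{d-4}\to\C^2\times\R^{d-4}$ omit the coordinate $z_j$. Let $\xi$ be a $d$-plane and let $v,w$ be an orthonormal basis of $\xi^\perp$, with complex components $v_j,w_j$. By Hodge duality $J_{\pi_j}(\xi)=|\operatorname{Im}(\overline{v_j}w_j)|$. Hence
\begin{equation}\label{e:wirtinger}
\sum_{j=1}^3J_{\pi_j}(\xi)\leq\sum_{j=1}^3|v_j||w_j|\leq1.
\end{equation}
Equality holds when $\xi^\perp$ is a complex line in $\C^3$, which is the case for the tangent planes of $Q$.

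The equation of $Q$ determines $z_1$ from $z_2$ and $z_3$ unless $z_2+z_3=0$, and on $Q$ this happens only on the null set $\{z_2=z_3=0\}$. By symmetry, each $\pi_j$ is injective on $Q$ off a null set. Thus $(\pi_j)_\sharp\cur{Q_R}$ has carrier $\pi_j(Q_R)$, and
\[
\Hd(Q_R)=\sum_j\Hd(\pi_j(Q_R)).
\]
If $S$ has carrier $F$ and $\partial S=\partial\cur{Q_R}$, then $(\pi_j)_\sharp S=(\pi_j)_\sharp\cur{Q_R}$ by the constancy theorem. So $\pi_j(F)$ contains almost all of $\pi_j(Q_R)$. Now \eqref{e:area} and \eqref{e:wirtinger} give $\Hd(F)\geq\Hd(Q_R)$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

The obstruction to a retraction is the following.

\begin{lem}\label{l:obstruction}
Let $E=E_1\cup E_2$ with $E_1,E_2$ closed, and let $a\in E_1$, $b\in E_2$. If $r$ is a local retraction onto $E$ whose domain contains the segment $[a,b]$, then
\[
\operatorname{diam}r([a,b])\geq\dist(a,E_1\cap E_2).
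\]
\end{lem}

\begin{proof}
The set $r([a,b])$ is connected and contains $a$ and $b$, so it meets $E_1\cap E_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
In each part it suffices to treat the smallest value of $n$.

(1) In \eqref{e:splitting} take $L=\R^{d-2}$, $W_1=\R^2$ and $W_2=\R^2\times\R$, so that $n=d+3$. Write points of $V_2$ as $(x,y_1,y_2,t)$ with $x\in L$.

Let $f$ be real analytic near $0\in L$, with $f(0)=0$. The minimal surface equation is elliptic and analytic. By the Cauchy--Kovalevskaya theorem it has an analytic solution $u(x,y_1,y_2)$ near a small closed ball $D\subset\R^d$ centered at $0$, such that
\[
u(x,y_1,0)=f(x),\qquad\partial_{y_2}u(x,y_1,0)=0.
\]
Let $E_2\subset V_2$ be the graph of $u|_D$. Let $E_1\subset V_1$ be a closed ball centered at $0$, of radius larger than that of $D$. By Lemma \ref{l:graph} and Proposition \ref{p:sum}, the current $\cur{E_1}+\cur{E_2}$ is size-minimizing. Its support $E_f=E_1\cup E_2$ is therefore a minimal set near $0$. Since $V_1\cap V_2=L$,
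\begin{equation}\label{e:intersection}
E_1\cap E_2=\{x\in L\cap D:f(x)=0\}.
\end{equation}

Choose $f(x)=|x|^{2N}$, where $N$ is an integer with $2N\beta>1$. Then $E_1\cap E_2=\{0\}$. For a unit vector $e\in L$ and small $s>0$, the points
\[
a_s=se\in E_1,\qquad b_s=(se,0,0,s^{2N})\in E_2
\]
are at distance $s^{2N}$. If there were a $\beta$-H\"older local retraction at $0$, Lemma \ref{l:obstruction} would give $Cs^{2N\beta}\geq s$ for all small $s$. This is false.

(2) Let $V_2=\C^3\times\R^{d-4}$ and
\[
L=\{(s,t,-t):s,t\in\R\}\times\R^{d-4}\subset V_2.
\]
Let $W_2$ be the orthogonal complement of $L$ in $V_2$, and let $W_1=\R^2$. Then $\dim L=d-2$ and $n=d+4$. Consider the real algebraic cone $E=V_1\cup Q$. By Lemma \ref{l:quadric} and Proposition \ref{p:sum}, its intersection with any closed ball centered at $0$ carries a size-minimizing current with boundary on the sphere. So $E$ is a minimal cone.

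At $(s,t,-t)$ the polynomial $z_1z_2+z_2z_3+z_3z_1$ takes the value $-t^2$. Hence $V_1\cap Q=\R(1,0,0)\times\R^{d-4}$. For $t>0$ put
\[
a_t=(1,t,-t)\in V_1,\qquad b_t=\Big(1,\,t,\,-\frac t{1+t}\Big)\in Q,
\]
with zero component in $\R^{d-4}$. Then $|a_t-b_t|\leq t^2$, whereas $\dist(a_t,V_1\cap Q)=\sqrt2\,t$.

Suppose that there is a $C$-Lipschitz local retraction at $0$. Its domain contains $[\rho a_t,\rho b_t]$ for some fixed $\rho>0$ and all small $t$. Lemma \ref{l:obstruction} gives $Ct^2\geq\sqrt2\,t$, which is false for small $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:topology}]
We use the sets $E_f$ constructed above. By \eqref{e:intersection}, the singular set of $E_f$ near $0$ is $\{f=0\}$. Every real analytic germ is the zero set of a single function, which proves (3).

By invariance of domain, the points of $\{f=0\}$ near $0$ are exactly those at which $E_f$ is not a topological manifold. So a homeomorphism of germs preserves this set. If $df(0)=0$, the unique tangent cone of $E_f$ at $0$ is $X=V_1\cup(V_2\cap\{t=0\})$, and its non-manifold set is $L$. For $f=|x|^2$ the non-manifold set of $E_f$ is a point. Since $\dim L\geq1$, this proves (1).

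For (2) take $f=\operatorname{Re}(x_1+ix_2)^N$ with $N\geq2$. Then $\{f=0\}$ is the product of $\R^{d-4}$ with a union of $2N$ rays. Its local homology at $0$ in degree $d-3$ has rank $2N-1$, so different values of $N$ give non-homeomorphic germs.
\end{proof}

\section{Sharpness of the dimensions}\label{s:sharp}

We first isolate a criterion in which minimality plays no role.

\begin{pro}\label{p:retract}
Let $E\subset\R^n$ be closed, with $0\in E$. Assume the following.
\begin{enumerate}
\item[(a)] For every $\lambda\in(0,1)$ we have $\sup_{\lambda\leq t\leq1}\dist(ty,E)=o(|y|)$ as $y\to0$ in $E$.
\item[(b)] There are $c,\Lambda,r_0>0$ such that, for every $y\in E$ with $0<|y|<r_0$, some $\Lambda$-Lipschitz map $r_y:B(y,c|y|)\to E$ fixes $E\cap B(y,c|y|)$.
\end{enumerate}
Then there is a Lipschitz local retraction onto $E$ at $0$.
\end{pro}

\begin{proof}
We may assume $c\leq1/10$.

\smallskip
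\noindent\textbf{Retraction of a conical neighborhood.}
Choose a maximal family of points $y_j\in E$ with $0<|y_j|<r_0$ for which the balls $B(y_j,\rho_j/100)$ are disjoint, where $\rho_j=c|y_j|$. If two balls $B(y,c|y|)$ and $B(y',c|y'|)$ meet, their radii differ by a factor at most $2$. This has two consequences. First, every $y\in E$ with $0<|y|<r_0$ lies within $3\rho_j/100$ of some $y_j$. Second, each $B(y_j,\rho_j)$ meets a bounded number of the others. So the indices can be divided into finitely many classes $I_1,\dots,I_q$, in each of which these balls are disjoint.

Let $\chi_j:\R^n\to[0,1]$ be $(4/\rho_j)$-Lipschitz, equal to $1$ on $B(y_j,\rho_j/4)$ and to $0$ outside $B(y_j,\rho_j/2)$. For $l=1,\dots,q$ define $g_l:\R^n\to\R^n$ by
\[
g_l(z)=z+\sum_{j\in I_l}\chi_j(z)\,\big(r_{y_j}(z)-z\big).
\]
If $z\in B(y_j,\rho_j/2)$, a nearest point of $E$ to $z$ lies in $B(y_j,\rho_j)$ and is fixed by $r_{y_j}$. Therefore
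\[
|r_{y_j}(z)-z|\leq(1+\Lambda)\dist(z,E)\leq(1+\Lambda)\rho_j/2.
\]
It follows that the summands are uniformly Lipschitz. They have disjoint supports, so $g_l$ is Lipschitz. Moreover $|g_l(z)-z|\leq(1+\Lambda)\dist(z,E)$ for all $z$, and in particular $g_l$ fixes $E$.

Put $R=g_q\circ\dots\circ g_1$, and let $M\geq1$ be a Lipschitz constant for $R$. Every partial composition moves $z$ by at most $(2+\Lambda)^q\dist(z,E)$. Hence there is $\delta\in(0,1/2)$ with the following property. If $0<|z|<r_0/2$ and $\dist(z,E)\leq\delta|z|$, then $z$ and its images under all partial compositions lie in a single ball $B(y_j,\rho_j/4)$. If $j\in I_l$, the map $g_l$ sends this ball into $E$, and the later maps fix $E$. Thus
\begin{equation}\label{e:R}
R(z)\in E\qquad\text{whenever }|z|<r_0/2\text{ and }\dist(z,E)\leq\delta|z|.
\end{equation}
Note also that $R(0)=0$, so that $|R(z)|\leq M|z|$.

\smallskip
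\noindent\textbf{Contraction of $E$.}
Let $\lambda=1/(2M)$. By (a) and \eqref{e:R} there is $r_1>0$ such that
\[
h_t(y):=R(ty)\in E\qquad\text{for all }y\in E_0:=E\cap B(0,r_1)\text{ and }t\in[\lambda,1].
\]
The map $h_1$ is the identity. The map $h:=h_\lambda$ is $\frac12$-Lipschitz and fixes $0$, so it sends $E_0$ into itself. Define $H:E_0\times[0,1]\to E$ by $H(y,0)=0$ and
\[
H(y,s)=h_{t_k(s)}\big(h^k(y)\big)\qquad\text{for }2^{-k-1}\leq s\leq2^{-k},\quad k\geq0.
\]
Here $h^k$ is the $k$-th iterate of $h$, and $t_k$ is the increasing affine map of $[2^{-k-1},2^{-k}]$ onto $[\lambda,1]$. The formulas agree at the endpoints of the intervals, and $H(y,1)=y$. The map $h^k$ is $2^{-k}$-Lipschitz, $|h^k(y)|\leq2^{-k}|y|$, and $|t_k'|\leq2^{k+1}$. So $H$ is continuous at $s=0$, and
\begin{equation}\label{e:H}
|H(y,s)-H(y',s')|\leq M|y-y'|+2M|y|\,|s-s'|.
\end{equation}

\smallskip
\noindent\textbf{Extension to a ball.}
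Let $B$ be the open ball about $0$ of radius $\min\{r_0/2,r_1/M\}$, and let $A=\{z\in B:\dist(z,E)<\delta|z|\}$. For $z\in A$ set
\[
s(z)=1-\frac{\dist(z,E)}{\delta|z|},\qquad r(z)=H(R(z),s(z)),
\]
and set $r=0$ on $B\setminus A$. Then $r$ maps $B$ into $E$ and fixes $E\cap B$.

On $A$, the local Lipschitz constant of $s$ at $z$ is at most $2/(\delta|z|)$. By \eqref{e:H}, that of $r$ is at most $M^2+4M^2/\delta$. Also $|r(z)|\leq2M^2|z|\,s(z)$ on $A$, so $r$ is continuous on $B$. Since $r$ is constant outside the open set $A$ and $B$ is convex, $r$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
\emph{Minimal sets of dimension at most $2$.} Translate the given point to $0$ and intersect $E$ with a small closed ball about it. We check the hypotheses of Proposition \ref{p:retract}.

Let $y_i\in E\setminus\{0\}$ tend to $0$. By Theorem \ref{t:David}(1), along a subsequence $E/|y_i|$ converges to a minimal cone $C$, and $y_i/|y_i|\to e\in C$. Since $te\in C$ for all $t\in[0,1]$, we get $\sup_{0\le t\le 1}\dist(ty_i,E)/|y_i|\to0$ along this subsequence. As the sequence was arbitrary, (a) holds.

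By Theorem \ref{t:David}(3) there is $\eta>0$ such that, in $B(e,2\eta)$, the cone $C$ is a plane or a $Y$-set with spine through $e$. By Corollary \ref{c:eps}, for large $i$ there is a $\Lambda(n)$-Lipschitz map $\R^n\to E$ fixing $E\cap B(y_i,\eta|y_i|/4)$. If (b) failed for $\Lambda=\Lambda(n)$, we could choose $y_i$ violating it with $c=r_0=1/i$, contrary to what we have just shown. So (b) holds.

\smallskip
\emph{Minimal cones of dimension $3$.} Let $E$ be such a cone, let $K=E\cap\partial B(0,1)$, and put $\sigma(z)=z/|z|$. We first apply Proposition \ref{p:retract} to $K$ at a point $x\in K$.

Let $y_i\in K\setminus\{x\}$ tend to $x$, and put $\rho_i=|y_i-x|$. Along a subsequence, $(E-x)/\rho_i$ converges to a minimal cone. Since $E$ is a cone, the limit is invariant under translation by $\R x$. It is therefore of the form $\R x\times C$ with $C\subset x^\perp$, and $C$ is a $2$-dimensional minimal cone by Theorem \ref{t:David}(2).

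The maps $w\mapsto(\sigma(x+\rho_iw)-x)/\rho_i$ converge locally uniformly to the orthogonal projection onto $x^\perp$. Hence $(K-x)/\rho_i\to C$ in the local Hausdorff sense, and (a) follows for $K$ as before.

We may assume that $(y_i-x)/\rho_i\to e\in C$. Near $e$, the set $\R x\times C$ is a plane or a $Y$-set with spine through $e$. By Corollary \ref{c:eps}, for some $\eta>0$ and all large $i$ there is a $\Lambda(n)$-Lipschitz map $B(y_i,\eta\rho_i)\to E$ fixing $E\cap B(y_i,\eta\rho_i)$. Its image is close to $x$, so its composition with $\sigma$ is a $2\Lambda(n)$-Lipschitz map into $K$ fixing $K\cap B(y_i,\eta\rho_i)$. Thus (b) holds for $K$, and there is a Lipschitz local retraction $r_x$ onto $K$ at $x$.

The map $z\mapsto|z|\,r_x(\sigma(z))$ is then a Lipschitz local retraction onto $E$ at $x$. By compactness of $K$ and scale invariance, $E$ has Lipschitz local retractions at all its nonzero points and satisfies (b) at the vertex. Condition (a) is trivial for a cone. A last application of Proposition \ref{p:retract} gives the retraction at the vertex.
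\end{proof}

\section{On retractions at the boundary}\label{s:boundary}

In the interior examples, analyticity restricts the set along which the two sheets meet. A smooth boundary imposes no such restriction.

\begin{proof}[Proof of Theorem \ref{t:boundary}]
In \eqref{e:splitting} take $L=\R^{d-2}$ and $W_1=W_2=\R^2$, with coordinates $(x,y_1,y_2)$ on $V_2$. Choose a smooth convex body $P\subset V_2\cap\{y_2\geq0\}$ containing $K\subset L$, and a smooth function $g\geq0$ on $L$ with zero set $K$. Let $E_2$ be the image of $P$ under the diffeomorphism
\[
(x,y_1,y_2)\mapsto(x,y_1,y_2+g(x)).
\]
Then $E_2$ is a smooth closed $d$-disc with $E_2\cap L=K$. Let $E_1\subset V_1$ be a closed ball containing $K$ in its interior. We have $E_1\cap E_2=K$, and the spheres $\partial E_1$ and $\partial E_2$ are disjoint. By Proposition \ref{p:sum}, the current $T=\cur{E_1}+\cur{E_2}$ is size-minimizing.

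\smallskip
\noindent\textbf{Uniqueness.}
Let $S$ be a size minimizer with $\partial S=\partial T$ and carrier $F$. By the constancy theorem $(p_i)_\sharp S=\cur{E_i}$, and equality holds throughout \eqref{e:chain}. Hence $J_{p_1}+J_{p_2}=1$ almost everywhere on $F$, and by \eqref{e:area} almost every point of $V_i$ has at most one preimage in $F$. It follows that $S$ has multiplicity one almost everywhere on $\{J_{p_i}>0\}$, for $i=1,2$, and so almost everywhere on $F$. Thus $\Mass(S)=\Hd(E_1)+\Hd(E_2)$.

Let $D\subset V_1$ be an open ball containing $E_1$, and put $S'=S+\cur{D\setminus E_1}$. This current has the same boundary as $\cur D+\cur{E_2}$, which is size-minimizing by Proposition \ref{p:sum}, and
\[
\Mass(S')\leq\Mass(S)+\Hd(D\setminus E_1)=\Size(\cur D+\cur{E_2}).
\]
Therefore $S'$ is mass-minimizing and equality holds. In particular $\|S'\|=\|S\|+\Hd|_{D\setminus E_1}$.

We use Almgren's regularity theorem \cite{Alm00}: away from $\spt\partial S'$, and outside a relatively closed set $\Sigma$ of Hausdorff dimension at most $d-2$, the support of the mass minimizer $S'$ is an embedded real analytic $d$-manifold. The set $D'=D\setminus(\Sigma\cup L)$ is open and connected, and it is disjoint from $\spt\partial S'$. Consider the points of $D'$ which have a neighborhood in $V_1$ contained in $\spt S'$. They form an open set, which is nonempty because $D\setminus E_1\subset\spt S'$. It is closed in $D'$ by analytic continuation. Hence $D'\subset\spt S'$.

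Consequently $\|S'\|\geq\Hd|_D$, and so $F$ contains almost all of $E_1$. The same argument in $V_2$ shows that $F$ contains almost all of $E_2$. Comparing measures, $F=E_1\cup E_2$ up to a null set. The identities $(p_i)_\sharp S=\cur{E_i}$ now give $S=T$.

\smallskip
\noindent\textbf{Absence of retractions.}
Suppose that $K$ is infinite and totally disconnected, and let $x$ be an accumulation point of $K$. Take distinct $a,b\in K$ close to $x$. Write $K=K_0\sqcup K_1$, with $K_0\ni a$ and $K_1\ni b$ compact. Choose continuous functions $\psi_i:E_i\to[0,1]$ equal to $0$ on $K_0$ and to $1$ on $K_1$. The formulas $\exp(\sqrt{-1}\,\pi\psi_1)$ on $E_1$ and $\exp(-\sqrt{-1}\,\pi\psi_2)$ on $E_2$ define a continuous map $E_1\cup E_2\to S^1$.

This map has degree one on any loop that runs from $a$ to $b$ in $E_1$ and returns in $E_2$. Such loops exist in every neighborhood of $x$, and none of them is contractible in $E_1\cup E_2$. A local retraction at $x$ would contract all sufficiently small loops. So there is none.
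\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{Alm76} F. J. Almgren, Jr., \emph{Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints}, Mem. Amer. Math. Soc. 4 (1976), no. 165.

\bibitem{Alm00} F. J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem{CES} M. Colombo, N. Edelen, L. Spolaor, \emph{The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. 120 (2022), 411--503.

\bibitem{Da09} G. David, \emph{H\"older regularity of two-dimensional almost-minimal sets in $\R^n$}, Ann. Fac. Sci. Toulouse Math. 18 (2009), 65--246.

\bibitem{Da10} G. David, \emph{$C^{1+\alpha}$-regularity for two-dimensional almost-minimal sets in $\R^n$}, J. Geom. Anal. 20 (2010), 837--954.

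\bibitem{Da14} G. David, \emph{Should we solve Plateau's problem again?}, in: Advances in analysis: the legacy of Elias M. Stein, Princeton Univ. Press, 2014, 108--145.

\bibitem{DDH} C. De Lellis, G. De Philippis, J. Hirsch, \emph{Nonclassical minimizing surfaces with smooth boundary}, J. Differential Geom. 122 (2022), 205--222.

\bibitem{DP09} T. De Pauw, \emph{Size minimizing surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 37--101.

\bibitem{DPH} T. De Pauw, R. Hardt, \emph{Size minimization and approximating problems}, Calc. Var. Partial Differential Equations 17 (2003), 405--442.

\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Li} X. Liang, \emph{Almgren-minimality of unions of two almost orthogonal planes in $\R^4$}, Proc. Lond. Math. Soc. 106 (2013), 1005--1059.

\bibitem{Liu} Z. Liu, \emph{On a conjecture of Almgren: area-minimizing submanifolds with fractal singular sets}, arXiv:2110.13137.

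\bibitem{Mo83} F. Morgan, \emph{On the singular structure of three-dimensional, area-minimizing surfaces}, Trans. Amer. Math. Soc. 276 (1983), 137--143.

\bibitem{Mo84} F. Morgan, \emph{Examples of unoriented area-minimizing surfaces}, Trans. Amer. Math. Soc. 283 (1984), 225--237.

\bibitem{Mo89} F. Morgan, \emph{Size-minimizing rectifiable currents}, Invent. Math. 96 (1989), 333--348.

\bibitem{Si} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.

\bibitem{Ta} J. E. Taylor, \emph{The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. 103 (1976), 489--539.

\end{thebibliography}

\end{document}
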